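\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}

\newtheorem{df}{\bf Definition}[section]
\newtheorem{thm}[df]{\bf Theorem}
\newtheorem{lem}[df]{\bf Lemma}
\newtheorem{prop}[df]{\bf Proposition}
\newtheorem{cor}[df]{\bf Corollary}
\newtheorem{rem}[df]{\bf Remark}
\newtheorem*{claim}{\bf Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\act}{\curvearrowright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{\bf Note on higher cohomology of Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
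We compute measurable cohomology groups of Bernoulli actions in degrees two and higher. For cocompact lattices in semisimple Lie groups and for fundamental groups of closed negatively curved manifolds, they agree with the cohomology of the group in an explicit range of degrees, with countable, real or circle coefficients. In particular, Popa's question on the second cohomology has a positive answer for many groups with property (T). As an application, we classify all Cartan inclusions over the corresponding orbit equivalence relations.
\end{abstract}

\section{Introduction}

Let $\Gamma\act Z$ be a Bernoulli action of a countable group and $A$ an abelian Polish group. The constant functions give a homomorphism
$$\iota\colon H^k(\Gamma,A)\to H^k(\Gamma,L^0(Z,A)).$$
By Popa's cocycle superrigidity theorem \cite{Po07}, it is bijective for $k=1$ when $\Gamma$ has property (T) and $A$ is countable, $\R$ or $\T$. The case $k=2$, $A=\T$ has a direct meaning for operator algebras: the target classifies the Cartan inclusions with the given orbit equivalence relation \cite{FM77}. Popa asked whether $\iota$ is still bijective in this case, see \cite[Section 6]{Po07} and \cite{Ji16}. Jiang \cite{Ji16} showed that it is not for certain groups with property (T), by producing extra classes from $H^2(\Gamma,\Z\Gamma)$. The problem remained whether the answer is positive for \textit{some} group with property (T). More generally, as far as we know, the second cohomology of a Bernoulli action has been computed only in cases where it vanishes, such as treeable ones.

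We solve this problem, and the method works in every degree. The map $\iota$ is bijective in the following cases.
\begin{itemize}
\item (Theorem \ref{thm-negative}) $\Gamma$ is the fundamental group of a closed negatively curved $n$-manifold, $A$ is countable and $k\leq n-2$. This bound is optimal.
\item (Theorem \ref{thm-lattice}) $\Gamma$ is a cocompact lattice in a semisimple Lie group, $A$ is countable, $\R$ or $\T$, and $k$ is below a bound read off from the root system. For $\mathrm{SL}(l,\R)$ and for $\mathrm{SO}(l,1)$, this covers all $k<(l-1)/2$.
\item (Corollary \ref{cor-Cartan}) In particular, $k=2$, $A=\T$, and $\Gamma$ is a cocompact lattice in $\mathrm{SL}(l,\R)$, $l\geq6$, or in $\mathrm{Sp}(l,1)$, $l\geq2$. These groups have property (T).
\end{itemize}

Our starting point is the construction of boundaries for Fock spaces by Hasegawa, Isono and Kanda \cite[Subsection 4.2]{HIK21}, which develops Ozawa's work on wreath products \cite{Oz06}. They attach to a configuration of particles a positive $\ell^1$-function $\omega$ which records where the particles are. Translations and creation operators change $\omega$ by an amount of lower order than $\|\omega\|_1$. Hence $\omega/\|\omega\|_1$ is an asymptotically equivariant probability measure, and this makes their boundary amenable.

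In Section \ref{sec-roots} we apply this idea to a rare event in a Bernoulli space. Now $\omega$ records how strongly the event biases each coordinate. Its total mass is controlled from below by an entropy, which is large, and its variation is controlled by a relative entropy, which is bounded. Sampling from $\omega/\|\omega\|_1$ cuts a cocycle of small support into finite pieces with little boundary. In Section \ref{sec-chains} we fill these pieces by geodesic cones and conclude that such a cocycle is a coboundary. This takes the place of property (T) in Popa's deformation argument. Real coefficients need a second use of the cutting, which shows that every measurable cocycle is cohomologous to a square integrable one.

\tableofcontents

\section{Preliminaries}

\subsection{Measurable cohomology}

Throughout, $\Gamma$ is a countably infinite group and $A$ is a countable abelian group, $\R$ or $\T$, written additively, with trivial $\Gamma$-action. We write $L^0(Z,A)$ for the $\Gamma$-module of measurable maps $Z\to A$ modulo null sets. For group cohomology we refer to \cite{Br82}.

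A \textit{Bernoulli action} is the shift on $Z_0^\Gamma$, where $Z_0$ is a nontrivial standard probability space. We reserve the notation $(X,\mu)$ for the one with atomless base. Thus $Z\times X\simeq X$ for every Bernoulli action $Z$.

\begin{df}\upshape
We say that $\Gamma$ is \textit{$k$-superrigid for $A$} if, for every Bernoulli action $Z$, the map $\iota$ is bijective in degrees $\leq k$ and injective in degree $k+1$. Equivalently,
$$H^q(\Gamma,L^0(Z,A)/A)=0\quad\text{for all }q\leq k.$$
\end{df}

The first item of the next lemma plays the role of Popa's untwisting theorem \cite[Theorem 3.1]{Po07} in higher degrees.

\begin{lem}\label{lem-descent}
\begin{enumerate}
\item Suppose that $\iota$ is bijective for $X$ in degrees $<k$. Then in degree $k$ it is injective, and its image is the set of classes whose two pull-backs to $X\times X$ agree.
\item If $\iota$ is surjective for $X$ in degrees $\leq k$, then $\Gamma$ is $k$-superrigid for $A$.
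\item If $\Gamma$ is $k$-superrigid for $A$, then so is every countable group which contains $\Gamma$ as a normal subgroup.
\item If $\Gamma$ is $k$-superrigid for $\R$ and $(k+1)$-superrigid for $\Z$, then it is $k$-superrigid for $\T$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Let $Z$ be a point or a Bernoulli action. Put $V_i:=L^0(Z\times X^{i+1},A)$ for $i\geq-1$, and define $\delta\colon V_{i-1}\to V_i$ by
$$(\delta F)(z,x_0,\ldots,x_i)=\sum_{j=0}^i(-1)^jF(z,x_0,\ldots,\widehat{x_j},\ldots,x_i).$$
If $\delta F=0$, then $F=\delta(F(\,\cdot\,,x_0,\,\cdot\,))$ for almost every fixed $x_0$, by Fubini's theorem. Hence $0\to V_{-1}\to V_0\to V_1\to\cdots$ is an exact sequence of $\Gamma$-modules, and there is a first quadrant spectral sequence
$$E_1^{i,q}=H^q(\Gamma,V_i)\ \Rightarrow\ H^{i+q}(\Gamma,V_{-1}).$$
For $q<k$, the assumption identifies every term of the $q$-th row with $H^q(\Gamma,A)$, and the differentials are $0,\id,0,\id,\ldots$. So $E_2^{i,q}=0$ for $i>0$ and $q<k$, which gives an exact sequence
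\begin{equation}\label{eq-descent}
0\to H^k(\Gamma,V_{-1})\to H^k(\Gamma,V_0)\to H^k(\Gamma,V_1).
\end{equation}
Item 1 is the case where $Z$ is a point.

2. By item 1 and induction, $\iota$ is bijective for $X$ in degrees $\leq k$ and injective in degree $k+1$. For a Bernoulli action $Z$, consider
$$H^q(\Gamma,A)\to H^q(\Gamma,L^0(Z,A))\to H^q(\Gamma,L^0(Z\times X,A)).$$
The composition is $\iota$ for $X$, and the second map is injective for $q\leq k$ by \eqref{eq-descent}. The assertion follows.

3. A Bernoulli action of the larger group restricts to a Bernoulli action of $\Gamma$. Apply the Hochschild--Serre spectral sequence to $L^0(Z,A)/A$.

4. Use the long exact sequence of
$$0\to L^0(Z,\Z)/\Z\to L^0(Z,\R)/\R\to L^0(Z,\T)/\T\to0.\qedhere$$
\end{proof}

\subsection{Drift of a probability density}\label{subsec-drift}

Let $I$ be a countable linearly ordered set and $\mu$ the uniform product measure on $\{\pm1\}^I$. Let $p$ be a probability density which depends on finitely many coordinates. On $\{p>0\}$ we define
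$$u^p_i(x):=\text{the conditional expectation of $x_i$ given $(x_j)_{j<i}$, under $p\,d\mu$}.$$
This is zero if $p$ does not depend on $x_i$, so $u^p(x)\in\ell^2(I)$ has finite support. It is a discrete version of F\"ollmer's drift \cite{Fo85}.

\begin{lem}\label{lem-entropy}
Let $p,q$ be two such densities.
\begin{enumerate}
\item If $q\leq Lp$, then $\int\|u^q-u^p\|_2^2\,q\,d\mu\leq2\log L$.
\item We have $\int\|u^q\|_2^2\,q\,d\mu\geq-\log\mu(q>0)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\kappa(s,t)$ be the relative entropy of the distribution on $\{\pm1\}$ with mean $s$ with respect to the one with mean $t$. Pinsker's inequality gives $\kappa(s,t)\geq(s-t)^2/2$, and $\log y\leq y-1$ gives $\kappa(s,0)\leq s^2$. The chain rule for relative entropy reads
$$\int\log(q/p)\,q\,d\mu=\int\sum_{i}\kappa(u_i^q,u_i^p)\,q\,d\mu.$$
If $q\leq Lp$, the left side is at most $\log L$. If $p=1$, it is at least $-\log\mu(q>0)$ by Jensen's inequality.
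\end{proof}

\subsection{Equivariant chains}\label{subsec-chains}

Let $M$ be a closed oriented $n$-manifold of nonpositive sectional curvature, $(Y,d)$ its universal cover and $\Gamma=\pi_1(M)$. The group $\Gamma$ is torsion-free. Fix a smooth triangulation of $M$, order its vertices and lift it to $Y$. Let $Y_m$ be the set of $m$-simplices and $\Sigma_m\subset Y_m$ a finite set of orbit representatives. Distances involving simplices are measured from their barycenters.

Let $\cC_m(A)$ be the group of measurable maps $a\colon X\to A^{Y_m}$, modulo null sets, such that $a(gx)(g\sigma)=a(x)(\sigma)$. We regard $a(x)$ as a locally finite $m$-chain and usually omit $x$. The complex $(\cC_\bullet(A),\partial)$ is $C_\bullet(Y,\Z)\otimes_\Gamma L^0(X,A)$. So Poincar\'e duality, which is natural in the coefficient module, gives
\begin{equation}\label{eq-duality}
H^k(\Gamma,L^0(X,A))\simeq H_{n-k}(\cC_\bullet(A)).
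\end{equation}
The image of $\iota$ corresponds to the cycles which do not depend on $x$.

For a $\Gamma$-invariant function $F\geq0$ on $X\times Y_m$, put
$$\E F:=\int_X\sum_{\sigma\in\Sigma_m}F(x,\sigma)\,d\mu(x).$$
If $F\geq 0$ is an invariant function on $X\times Y_m\times Y_{m'}$, a change of variables gives the \textit{mass transport principle}
$$\E\sum_{\tau}F(\,\cdot\,,\,\cdot\,,\tau)=\E\sum_{\sigma}F(\,\cdot\,,\sigma,\,\cdot\,).$$
For $t\in A$ let $|t|_0$ be $0$ if $t=0$ and $1$ otherwise. For $t\in\R$ let $|t|_1=|t|$. We put $\|a\|_0:=\E|a|_0$ and, for real chains, $\|a\|_p:=(\E|a|^p)^{1/p}$ for $p\geq1$. An estimate on a chain $a$ stated \textit{for $j=0,1$} is meant for $j=0$, and also for $j=1$ when $A=\R$ and $\|a\|_1<\infty$.

\section{Almost equivariant measures on rare events}\label{sec-roots}

In this section $\Gamma$ is arbitrary. The theorem below assigns to each point of a rare event a \textit{root} in $\Gamma$, in such a way that points of one orbit tend to agree on it. For exact groups, Fr\k{a}czyk \cite{Fr25} proved the closely related statement that sparse factor of iid sets are approximately hyperfinite; see \cite{CHV20} for earlier results on trees. We need a version with weights.

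\begin{thm}\label{thm-root}
For every $\eta>0$ there is $\eps>0$ with the following property. If $f\geq0$ is integrable on $X$ and $\mu(f>0)\leq\eps$, then there is a measurable map $r\colon X\to\Gamma$ with finite range such that, for all $s\in\Gamma$,
$$\int_{\{r(sx)\neq s\,r(x)\}}\min\{f(x),f(sx)\}\,d\mu(x)\leq\eta\int f\,d\mu.$$
\end{thm}

We will pass from probability measures to points by a standard coupling, compare \cite{KT02}.

\begin{lem}\label{lem-sampling}
Let $(\xi_g)_{g\in\Gamma}$ be independent exponential variables of mean one. For a finitely supported probability measure $\nu$ on $\Gamma$, let $r_\nu$ be the element $g$ minimizing $\xi_g/\nu(g)$. Then $\mathbb P(r_\nu\neq r_{\nu'})\leq\|\nu-\nu'\|_1$.
\end{lem}
\begin{proof}
If $\nu(g)\nu'(g)>0$, then
$$\mathbb P(r_\nu=r_{\nu'}=g)=\left(\sum_h\max\left\{\frac{\nu(h)}{\nu(g)},\frac{\nu'(h)}{\nu'(g)}\right\}\right)^{-1}\geq\frac{\min\{\nu(g),\nu'(g)\}}{\sum_h\max\{\nu(h),\nu'(h)\}}.$$
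Summing over $g$ and writing $\|\nu-\nu'\|_1=2t$, we get $\mathbb P(r_\nu=r_{\nu'})\geq(1-t)/(1+t)\geq1-2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-root}]
We may assume $\eta<1$ and $\int f\,d\mu=1$. Put $\theta:=\eta/7$ and $L:=\sqrt{2\log(1/\theta)}$. Choose $\eps<1/2$ so small that
\begin{equation}\label{eq-eps}
\theta\left(\sqrt{-\log(2\eps)}-L\right)>2L.
\end{equation}
Realize $X$ as $\{\pm1\}^{\Gamma\times\N}$ with $(gx)_{(h,i)}=x_{(g^{-1}h,i)}$. Approximating $f$ by a simple function, and its level sets by cylinder sets, we find a probability density $p$ with
$$\|f-p\|_1\leq\theta,\qquad\mu(p>0)\leq2\eps,$$
which depends on finitely many coordinates. These lie in $I:=\Gamma\times\{1,\ldots,l\}$ for some $l$.

The remaining coordinates are an independent source of randomness. From those indexed by $\{g\}\times\{l+1,l+2,\ldots\}$ we produce, by the same rule for every $g$, independent uniform variables $U_{(g,1)},\ldots,U_{(g,l)}$ in $[0,1]$ and an independent exponential variable $\xi_g$. Order $I$ by the values of $U$, and let $u^p$ be the drift for this order. Define
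$$\omega_p(x):=\sum_{(g,i)\in I}u^p_{(g,i)}(x)^2\,\delta_g\in\ell^1(\Gamma)^+,\qquad\nu_p(x):=\frac{\omega_p(x)}{\|\omega_p(x)\|_1}.$$
Let $r(x)$ be the point $r_{\nu_p(x)}$ of Lemma \ref{lem-sampling}, and put $r(x)=e$ if $p(x)=0$ or $\omega_p(x)=0$. The range of $r$ is finite.

Fix $s\in\Gamma$, and put $p':=p\circ s$ and $p_*:=\min\{p,p'\}$. The construction gives $\omega_p(sx)=s\cdot\omega_{p'}(x)$. Hence $s^{-1}r(sx)=r_{\nu_{p'}(x)}$ whenever $\nu_{p'}(x)$ is defined, with the same variables $U$ and $\xi$ as for $r(x)$.

\begin{claim}
For every fixed order on $I$, the set
$$B:=\{x\in\{\pm1\}^I\mid p_*(x)>0,\ \|u^p(x)-u^{p'}(x)\|_2\geq\theta\|u^p(x)\|_2\}$$
satisfies $\int_Bp_*\,d\mu<\theta$.
\end{claim}
\begin{proof}
Otherwise $q:=p_*1_B/\int_Bp_*\,d\mu$ is a density depending on finitely many coordinates, with $q\leq p/\theta$, $q\leq p'/\theta$ and $\mu(q>0)\leq2\eps$. In the norm of $L^2(q\,d\mu;\ell^2(I))$, Lemma \ref{lem-entropy} gives
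$$\|u^p-u^q\|\leq L,\qquad\|u^{p'}-u^q\|\leq L,\qquad\|u^q\|\geq\sqrt{-\log(2\eps)}.$$
Since $q$ is supported in $B$, we get
$$\theta\left(\sqrt{-\log(2\eps)}-L\right)\leq\theta\|u^p\|\leq\|u^p-u^{p'}\|\leq2L,$$
contrary to \eqref{eq-eps}.
\end{proof}

On $\{p_*>0\}\setminus B$, both $u^p$ and $u^{p'}$ are nonzero and the corresponding unit vectors are at distance at most $2\theta$. By the Cauchy--Schwarz inequality, $\|\nu_p-\nu_{p'}\|_1\leq4\theta$ there. We integrate first in $\xi$, using Lemma \ref{lem-sampling}, and then in the other variables. This gives
$$\int_{\{r(sx)\neq s\,r(x)\}}p_*\,d\mu\leq\theta+4\theta.$$
Replacing $p_*$ by $\min\{f,f\circ s\}$ changes the integral by at most $2\theta$.
\end{proof}

\section{Superrigidity for nonpositively curved manifolds}\label{sec-chains}

\subsection{Basic setting}

We use the notation of Subsection \ref{subsec-chains}. For $o\in Y$ and $t>0$, let $\pi_{o,t}$ be the radial projection from $\{y\mid d(o,y)\geq t\}$ to the sphere of radius $t$ about $o$. It is $1$-Lipschitz.

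\begin{df}\upshape\label{df-contracting}
Let $m\geq1$. We call $M$ \textit{$m$-contracting} if there is a $\Gamma$-invariant metric $D$ on $Y$, bi-Lipschitz equivalent to $d$, such that
$$\|{\wedge^m}d\pi_{o,t}(y)\|\leq e^{-D(\pi_{o,t}(y),y)}\quad\text{whenever }d(o,y)\geq t>0.$$
We call $M$ \textit{strongly $m$-contracting} if $D$ can be chosen so that, in addition,
$$\sup_{y\in Y}\int_Ye^{-sD(y,y')}\,dy'<\infty\quad\text{for some }s<2.$$
\end{df}

Both properties pass from $m$ to $m+1$, with the same $D$. Examples are given in Subsection \ref{subsec-examples}. This section is devoted to the following result.

\begin{thm}\label{thm-main}
Let $k\geq1$.
\begin{enumerate}
\item If $M$ is $(n-k-1)$-contracting, then $\Gamma$ is $k$-superrigid for every countable abelian group.
\item If $M$ is strongly $(n-k-1)$-contracting and $(n-k-2)$-contracting, then $\Gamma$ is $k$-superrigid for $\R$ and for $\T$.
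\end{enumerate}
\end{thm}

Fix a base point $o\in Y$. Below, $C$ denotes constants which depend only on the geometric data, and which may change from line to line. The first lemma is a randomized form of the Federer--Fleming deformation \cite{FF60}.

\begin{lem}\label{lem-cone}
There are a probability space $(\Omega,dv)$ and a measurable family of homomorphisms $h_v\colon C_m(Y,\Z)\to C_{m+1}(Y,\Z)$, for $v\in\Omega$ and $0\leq m\leq n-1$, with the following properties.
\begin{enumerate}
\item $\partial h_v+h_v\partial=\id$ on $C_m(Y,\Z)$ for $1\leq m\leq n-1$.
\item For $\tau\in Y_m$, the chain $h_v\tau$ is supported within distance $C$ of the geodesic from $o$ to $\tau$.
\item If $M$ is $m$-contracting, then for all $\tau\in Y_m$ and $\sigma\in Y_{m+1}$,
$$\int|(h_v\tau)(\sigma)|\,dv\leq Ce^{-D(\sigma,\tau)},\qquad\int\|h_v\tau\|_{\ell^1}\,dv\leq C.$$
\end{enumerate}
\end{lem}
\begin{proof}
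Let $W_i\subset Y$ be the complement of the $(n-i-1)$-skeleton of the dual cell decomposition. It deformation retracts to the $i$-skeleton of $Y$, so $H_i(W_i,W_{i-1})=C_i(Y,\Z)$. Call a piecewise smooth chain \textit{admissible} if, for every $i$, its $i$-dimensional faces lie in $W_i$. An admissible $i$-chain $c$ has a class $P(c)\in C_i(Y,\Z)$, and $\partial P(c)=P(\partial c)$. The coefficient of $\sigma$ in $P(c)$ is the intersection number of $c$ with the dual cell $\sigma^\vee$.

Take vector fields $V_1,\ldots,V_N$ on $M$ which span every tangent space. For $v\in\R^N$, let $F_v\colon Y\to Y$ be the time one flow of the lift of $\sum v_iV_i$. Let $\Omega$ be a ball about $0$ with normalized Lebesgue measure. If it is small enough, then $v\mapsto F_v(y)$ is a submersion on $\overline\Omega$ for every $y$, each $F_v$ moves points by at most $1$, and $F_v\tau$ is admissible for every simplex $\tau$. The homotopy $(F_{tv})_{0\leq t\leq1}$ then shows $P(F_v\tau)=\tau$.

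Let $o*\tau$ be the geodesic cone, with the smooth parametrization
$$[0,1]\times\tau\ni(t,y)\mapsto\exp_o(t\exp_o^{-1}y).$$
By Sard's theorem, for almost every $v$, all the chains $F_v(o*\tau)$ and their faces are transverse to all open simplices of the barycentric subdivision. In particular they are admissible. We discard the other $v$ and put
$$h_v\tau:=P(F_v(o*\tau)).$$
For $m\geq1$, we have $\partial(o*\tau)=\tau-o*\partial\tau$ up to a constant face, which contributes zero. This proves item 1. Item 2 follows from convexity of the distance function.

Since $v\mapsto F_v(y)$ is a submersion and $M$ is compact, the coarea formula gives the Crofton type inequality
$$\int\#\big(F_v(o*\tau)\cap\sigma^\vee\big)\,dv\leq C\,\mathrm{vol}_{m+1}\big((o*\tau)\cap N_\sigma\big),$$
where $N_\sigma$ is the $1$-neighborhood of $\sigma^\vee$, and points and volumes are counted with multiplicity. Radial geodesics are orthogonal to spheres. So the volume on the right is at most
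$$\int_\tau\int_{\{t\leq d(o,y)\,\mid\,\pi_{o,t}(y)\in N_\sigma\}}\|{\wedge^m}d\pi_{o,t}(y)\|\,dt\,dy\leq Ce^{-D(\sigma,\tau)}.$$
This is the first estimate of item 3. By item 2, for each $i\in\N$ there are at most $C$ simplices $\sigma$ with $i\leq d(\sigma,\tau)<i+1$ that can occur in $h_v\tau$. So the second estimate follows by summing a geometric series.
\end{proof}

Being integer matrices, the $h_v$ act on finite chains with any coefficients. We put $h_v^g:=gh_vg^{-1}$ for $g\in\Gamma$.

\subsection{Cutting sparse chains}

From here to the end of Subsection \ref{subsec-real}, $A$ is countable or $\R$.

\begin{lem}\label{lem-cut}
Let $1\leq m\leq n$ and $\eta>0$. There is $\eps>0$ such that, for every $a\in\cC_m(A)$ with $\|a\|_0\leq\eps$, there is a $\Gamma$-equivariant measurable map $R\colon X\times(Y_m\cup Y_{m-1})\to\Gamma$ with the following properties.
\begin{enumerate}
\item The distance $d(\sigma,R(x,\sigma)o)$ is bounded, with a bound that may depend on $a$.
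\item Put $a_g:=a\,1_{\{R=g\}}$, $z_g:=(\partial a)\,1_{\{R=g\}}$ and $w_g:=\partial a_g-z_g$. Then
$$\E\sum_{g\in\Gamma}|w_g|_j\leq\eta\|a\|_j\quad\text{for }j=0,1.$$
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $a\neq0$. For the one or two relevant values of $j$, put
$$f_j(x):=\|a\|_j^{-1}\sum_{\sigma\in\Sigma_m}|a(x)(\sigma)|_j,\qquad f:=\sum_jf_j.$$
Then $\int f\,d\mu\leq2$ and $\mu(f>0)\leq\|a\|_0$. Apply Theorem \ref{thm-root} to $f$ with a constant $\eta'$, to be specified, and put
$$R(x,g\sigma):=g\,r(g^{-1}x)\quad\text{for }\sigma\in\Sigma_m,\ g\in\Gamma.$$
For $\tau\in Y_{m-1}$, choose an $m$-simplex $\sigma\supset\tau$ on which $|a|$ is largest if $A=\R$, and on which $|a|_0$ is largest otherwise. Ties are broken by a fixed $\Gamma$-invariant rule. Put $R(x,\tau):=R(x,\sigma)$. Item 1 holds because $r$ has finite range.

If $g\neq R(\tau)$, then $w_g(\tau)=\partial a_g(\tau)$. Moreover $\sum_gw_g(\tau)=0$. By the choice of $R(\tau)$, it follows that
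$$\sum_g|w_g(\tau)|_j\leq2\sum_{\substack{\sigma\supset\tau\\R(\sigma)\neq R(\tau)}}|a(\sigma)|_j\leq2\sum_{\substack{\sigma,\sigma'\supset\tau\\R(\sigma)\neq R(\sigma')}}\min\{|a(\sigma)|_j,|a(\sigma')|_j\}.$$
Each pair $(\sigma,\sigma')$ is a translate of $(\sigma_1,s^{-1}\sigma_2)$ for some $\sigma_1,\sigma_2\in\Sigma_m$ and $s\in\Gamma$. The values of $a(x)$ on the latter pair are $a(x)(\sigma_1)$ and $a(sx)(\sigma_2)$, and the values of $R$ are $r(x)$ and $s^{-1}r(sx)$. So, by Theorem \ref{thm-root}, the integral of the corresponding term is at most $2\eta'\|a\|_j$. As $\tau$ runs through $\Sigma_{m-1}$, there are at most $C$ terms. It suffices to take $\eta'=\eta/(4C)$.
\end{proof}

\begin{prop}\label{prop-sparse}
Let $2\leq m\leq n-1$ and suppose that $M$ is $(m-1)$-contracting. There is $\eps>0$ such that every cycle $a\in\cC_m(A)$ with $\|a\|_0\leq\eps$ has the form $a=\partial\phi$, where $\phi\in\cC_{m+1}(A)$ and $\|\phi\|_j\leq C\|a\|_j$ for $j=0,1$.
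\end{prop}
\begin{proof}
Apply Lemma \ref{lem-cut} with a constant $\eta$. Each $a_g$ is a finite chain, and $\partial a_g=w_g$ because $\partial a=0$. Put
$$\phi_v:=\sum_gh_v^ga_g,\qquad a'_v:=\sum_gh_v^gw_g.$$
The $g$-th terms are supported at bounded distance from $go$, so the sums are locally finite. They define equivariant chains, and $a=\partial\phi_v+a_v'$ by item 1 of Lemma \ref{lem-cone}. In particular $a_v'$ is a cycle.

The functions $|\cdot|_j$ are subadditive and even. So item 3 of Lemma \ref{lem-cone} and the mass transport principle give
$$\int\|\phi_v\|_j\,dv\leq C\|a\|_j,\qquad\int\|a_v'\|_j\,dv\leq C\,\E\sum_g|w_g|_j\leq C\eta\|a\|_j.$$
These are at most four inequalities. By Markov's inequality, there is one $v$ for which they all hold without the integral, after multiplying the right sides by $5$. We fix $\eta$ with $5C\eta\leq1/2$, and let $\eps$ be the corresponding constant. Then
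$$a=\partial\phi_v+a_v',\qquad\|\phi_v\|_j\leq5C\|a\|_j,\qquad\|a_v'\|_j\leq\tfrac12\|a\|_j.$$

Repeating the argument, we get cycles $a^{(i)}$ and chains $\phi^{(i)}$ such that $a^{(0)}=a$ and
$$a^{(i)}=\partial\phi^{(i)}+a^{(i+1)},\qquad\|a^{(i)}\|_j\leq2^{-i}\|a\|_j,\qquad\|\phi^{(i)}\|_j\leq5C\,2^{-i}\|a\|_j.$$
By the Borel--Cantelli lemma, almost surely each simplex lies in the support of only finitely many $a^{(i)}$ and $\phi^{(i)}$. Hence $\phi:=\sum_i\phi^{(i)}$ is well defined and has the required properties.
\end{proof}

\subsection{The case of countable coefficients}

We now combine Proposition \ref{prop-sparse} with Popa's malleability \cite{Po07}.

\begin{proof}[Proof of item 1 in Theorem \ref{thm-main}]
By Lemma \ref{lem-descent}, it is enough to show that $\iota$ is bijective for $X$ in each degree $q\leq k$. For $q=0$ this is ergodicity. Let $1\leq q\leq k$ and assume the statement in lower degrees. Put $m:=n-q$, so that $2\leq m\leq n-1$ and $M$ is $(m-1)$-contracting. Using \eqref{eq-duality}, represent a given class by a cycle $c\in\cC_m(A)$.

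Realize $X$ as $\R^\Gamma$ with the standard Gaussian product measure. The rotations
$$\alpha_t(x,y):=(x\cos t+y\sin t,\,-x\sin t+y\cos t)$$
preserve the measure of $X\times X$ and commute with $\Gamma$. Put $\widetilde c(x,y):=c(x)$. The flow $\alpha$ is continuous in measure and $A$ is discrete, so $\|\widetilde c\circ\alpha_t-\widetilde c\|_0\to0$ as $t\to0$.

We apply Proposition \ref{prop-sparse} on $X\times X\simeq X$. It shows that $\widetilde c\circ\alpha_t-\widetilde c$ is a boundary for $t=\pi/(2N)$ with $N$ large. Compose with $\alpha_{it}$ and sum over $0\leq i<N$. We find that $c(y)-c(x)$ is a boundary on $X\times X$. Item 1 of Lemma \ref{lem-descent} completes the induction.
\end{proof}

\subsection{The case of real and circle coefficients}\label{subsec-real}

A small rotation changes a real cycle on a set of large measure, so the preceding proof does not apply. Instead we improve integrability, in two steps.

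\begin{prop}\label{prop-L1}
Let $3\leq m\leq n-1$ and suppose that $M$ is $(m-2)$-contracting. Then every cycle $c\in\cC_m(\R)$ is homologous to a cycle $c'$ with $\|c'\|_1<\infty$.
\end{prop}
\begin{proof}
Put $a:=c\,1_{\{|c|>T\}}$, so that $\|a\|_0\to0$ as $T\to\infty$. The cycle $\partial a=-\partial(c-a)$ is bounded, and $\|\partial a\|_0\leq C\|a\|_0$. For large $T$, Proposition \ref{prop-sparse} in dimension $m-1$ gives $\psi$ with
$$\partial\psi=\partial a,\qquad\|\psi\|_1<\infty,\qquad\|\psi\|_0\leq C\|a\|_0.$$
For large $T$, the cycle $a-\psi$ is then a boundary, by Proposition \ref{prop-sparse} in dimension $m$. Take $c':=(c-a)+\psi$.
\end{proof}

For the second step we use the averaged operators $h:=\int h_v\,dv$ and $h^g:=ghg^{-1}$ on real chains. They satisfy items 1 and 2 of Lemma \ref{lem-cone}. If $M$ is $m$-contracting, then $|(h^g\tau)(\sigma)|\leq Ce^{-D(\sigma,\tau)}$ and $\|h^g\tau\|_{\ell^1}\leq C$ for $\tau\in Y_m$.

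\begin{lem}\label{lem-kernel}
Let $m\leq n-1$ and suppose that $M$ is strongly $m$-contracting. There is $p_0>2$ such that the following hold for $p\in\{2,p_0\}$.
\begin{enumerate}
\item The operator $h$ is bounded from $\ell^p(Y_m)$ to $\ell^p(Y_{m+1})$.
\item Let $R\colon X\times Y_m\to\Gamma$ be equivariant and measurable, with $d(\tau,R(x,\tau)o)$ bounded. Then
$$Kz:=\sum_\tau z(\tau)\,h^{R(\tau)}\tau$$
satisfies $\|Kz\|_p\leq C\|z\|_p$ for all $z\in\cC_m(\R)$, with $C$ independent of $R$.
\end{enumerate}
\end{lem}
\begin{proof}
By Definition \ref{df-contracting}, there is $1<s<2$ with $\sup_\sigma\sum_\tau e^{-sD(\sigma,\tau)}<\infty$. Choose $p_0>2$ whose conjugate exponent exceeds $s$. Let $p'$ be conjugate to $p$, and put $\beta:=p(1-s/p')>0$. Write $K(\sigma,\tau)$ for the matrix of the operator in either item. H\"older's inequality gives
$$|Kz(\sigma)|^p\leq C\sum_{\tau:\,K(\sigma,\tau)\neq0}e^{-\beta D(\sigma,\tau)}|z(\tau)|^p.$$
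For fixed $\tau$, the simplices $\sigma$ with $K(\sigma,\tau)\neq0$ lie within distance $C$ of one geodesic starting at $\tau$. So the sum of $e^{-\beta D(\sigma,\tau)}$ over these $\sigma$ is at most $C$. Item 1 follows by summing over $\sigma$, and item 2 by mass transport.
\end{proof}

\begin{prop}\label{prop-L2}
Let $2\leq m\leq n-1$ and suppose that $M$ is strongly $(m-1)$-contracting. Then every cycle $c\in\cC_m(\R)$ with $\|c\|_1<\infty$ is homologous to a cycle $c'$ with $\|c'\|_2<\infty$.
\end{prop}
\begin{proof}
Take $p_0$ from Lemma \ref{lem-kernel} in dimension $m-1$, and put $\gamma:=1/2-1/p_0$.

\begin{claim}
There is $C_1\geq1$ such that, for every $0<\theta<1$, there is $0<\eps\leq1$ with the following property. Let $b+a$ be a cycle such that $\|b\|_{p_0}<\infty$, $\|a\|_1\leq\eps$, and $|a|\geq1$ on the support of $a$. Then $b+a=b'+a'+\partial\phi$, where $|a'|\geq1$ on the support of $a'$ and
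\begin{align*}
\|a'\|_1&\leq\theta\|a\|_1,&\|b'\|_{p_0}+1&\leq C_1(\|b\|_{p_0}+1),\\
\|\phi\|_1&\leq C_1\|a\|_1,&\|b'-b\|_2&\leq C_1(\|b\|_{p_0}+1)\|a\|_1^\gamma.
\end{align*}
\end{claim}
\begin{proof}
Since $\|a\|_0\leq\|a\|_1\leq\eps$, we can apply Lemma \ref{lem-cut} to $a$, with a constant $\eta$. Put $z:=\partial a=-\partial b$ and
$$\phi:=\sum_gh^ga_g,\qquad w:=\sum_gh^gw_g.$$
Then $a=\partial\phi+Kz+w$, where $Kz=\sum_gh^gz_g$ is as in Lemma \ref{lem-kernel}. Mass transport gives $\|\phi\|_1\leq C\|a\|_1$ and $\|w\|_1\leq C\eta\|a\|_1$. Choose $\eta$ with $C\eta\leq\theta$, and put
$$a':=w\,1_{\{|w|\geq1\}},\qquad b':=b+Kz+(w-a').$$
For $p\in\{2,p_0\}$, we have $\|w-a'\|_p^p\leq\|w\|_1\leq\|a\|_1\leq1$. Lemma \ref{lem-kernel} and H\"older's inequality give
$$\|Kz\|_{p_0}\leq C\|b\|_{p_0},\qquad\|Kz\|_2\leq C\|z\|_{p_0}\|z\|_0^\gamma\leq C\|b\|_{p_0}\|a\|_1^\gamma.$$
None of these constants depends on $\theta$, so the claim follows.
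\end{proof}

Fix $\theta$ with $C_1\theta^\gamma<1$. Choose $T\geq1$ so that $a^{(0)}:=c\,1_{\{|c|>T\}}$ satisfies $\|a^{(0)}\|_1\leq\eps$, and put $b^{(0)}:=c-a^{(0)}$. Iterating the claim, we obtain $a^{(i)},b^{(i)},\phi^{(i)}$ with
$$\|a^{(i)}\|_1\leq\theta^i,\qquad\|\phi^{(i)}\|_1\leq C_1\theta^i,\qquad\|b^{(i+1)}-b^{(i)}\|_2\leq C_1(C_1\theta^\gamma)^i(\|b^{(0)}\|_{p_0}+1).$$
So $b^{(i)}$ converges in $L^2$ to some $c'$, the series $\phi:=\sum_i\phi^{(i)}$ converges in $L^1$, and $c=c'+\partial\phi$.
\end{proof}

\begin{proof}[Proof of item 2 in Theorem \ref{thm-main}]
Let $1\leq q\leq k$ and $m:=n-q$. By Propositions \ref{prop-L1} and \ref{prop-L2}, every class in $H_m(\cC_\bullet(\R))$ has a square integrable representative.

Realize $X$ as $\{\pm1\}^{\Gamma\times\N}$. As $\Gamma$ is torsion-free, it permutes the nonconstant Walsh functions freely. Hence $L^2(X,\R)=\R\oplus(\ell^2(\Gamma)\otimes\cK)$ for a real Hilbert space $\cK$ with trivial action. The complex of square integrable chains therefore splits as
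$$C_\bullet(M,\R)\oplus\big(\ell^2(Y_\bullet)\otimes\cK\big),$$
where the first summand consists of the chains not depending on $x$. By Lemma \ref{lem-kernel}, $h$ is bounded on $\ell^2(Y_{m-1})$ and on $\ell^2(Y_m)$. So $\partial h+h\partial=\id$ holds on $\ell^2(Y_m)\otimes\cK$, by density. Thus the second summand has no homology in dimension $m$, and $\iota$ is surjective in degree $q$. It is also surjective in degree $0$.

By item 2 of Lemma \ref{lem-descent}, $\Gamma$ is $k$-superrigid for $\R$. By item 1 of the theorem, it is $(k+1)$-superrigid for $\Z$. Item 4 of Lemma \ref{lem-descent} gives the statement for $\T$.
\end{proof}

\section{Examples and application to von Neumann algebras}

\subsection{Examples}\label{subsec-examples}

\subsection*{Negatively curved manifolds}

\begin{thm}\label{thm-negative}
Let $M$ be a closed manifold of dimension $n\geq3$ with sectional curvature at most $-1$ and volume entropy $Q$. Put $\Gamma=\pi_1(M)$.
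\begin{enumerate}
\item $\Gamma$ is $(n-2)$-superrigid for every countable abelian group.
\item If $1\leq k<n-1-Q/2$, then $\Gamma$ is $k$-superrigid for $\R$ and for $\T$.
\end{enumerate}
\end{thm}
\begin{proof}
By item 3 of Lemma \ref{lem-descent}, we may assume that $M$ is oriented. Rauch's comparison theorem gives
$$\|d\pi_{o,t}(y)\|\leq\frac{\sinh t}{\sinh d(o,y)}\leq e^{t-d(o,y)}.$$
So $M$ is $m$-contracting for every $m\geq1$, with $D=m\,d$, and strongly so if $Q<2m$. In item 2, the inequality $Q\geq n-1$ implies $n\geq2k+2$, hence $n-k-2\geq1$. Now apply Theorem \ref{thm-main}.
\end{proof}

\begin{rem}\upshape
The degree $n-2$ is optimal. Suppose that $M$ is oriented and that $\iota$ is bijective for $X$ and $A=\Z/2\Z$ in degree $n-1$. Then it is injective in degree $n$, by Lemma \ref{lem-descent}. By duality, the constant function $1$ is nonzero in the coinvariants of $L^0(X,\Z/2\Z)$. But every Cayley graph of a nonamenable group has a factor of iid perfect matching \cite{CL17}. Such a matching expresses $1$ as a finite sum $\sum_s(f_s+s\cdot f_s)$, a contradiction.
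\end{rem}

\subsection*{Cocompact lattices}

Let $G$ be a connected linear semisimple Lie group without compact factors and $Y$ its symmetric space, of dimension $n$. Let $\alpha_1,\ldots,\alpha_N$ be the positive restricted roots, repeated according to multiplicity, and put $\Lambda:=\alpha_1+\cdots+\alpha_N$. Define
$$\theta_k:=\max_{H}\ \max_{|J|\leq k}\ \frac{\sum_{i\in J}\alpha_i(H)}{\Lambda(H)},$$
where $H$ runs through the nonzero vectors in the closed positive Weyl chamber. It suffices to let $H$ run through its extreme rays.

\begin{thm}\label{thm-lattice}
Let $\Gamma$ be a cocompact lattice in $G$ and $k\geq1$.
\begin{enumerate}
\item If $\theta_k<1$, then $\Gamma$ is $k$-superrigid for every countable abelian group.
\item If $\theta_k<1/2$, then $\Gamma$ is $k$-superrigid for $\R$ and for $\T$.
\end{enumerate}
\end{thm}
\begin{proof}
By Selberg's lemma and item 3 of Lemma \ref{lem-descent}, we may assume that $\Gamma$ is torsion-free. Then $M=\Gamma\backslash Y$ is closed, oriented and nonpositively curved.

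Let $H(y,y')$ be the distance with values in the Weyl chamber. If $y_0$ is the base point, then $\Lambda(H(y_0,gy_0))=\log\|{\wedge^N}\mathrm{Ad}(g)\|$. So $\Lambda(H(y,y'))$ is a $G$-invariant metric, bi-Lipschitz equivalent to $d$. In polar coordinates, the volume density is at most $Ce^{\Lambda(H)}$. Hence
$$\int_Ye^{-s\Lambda(H(y,y'))}\,dy'<\infty\quad\text{for all }s>1.$$

Along a geodesic of unit direction $H_0$, the normal Jacobi fields vanishing at time $0$ are spanned by parallel orthonormal fields multiplied by $\sinh(\alpha_i(H_0)t)$, or by $t$ in the flat directions \cite{He78}. Put $H:=H(\pi_{o,t}(y),y)$. On the tangent space of the sphere through $y$, the $n-1$ singular values of $d\pi_{o,t}(y)$ are thus bounded by $e^{-\alpha_1(H)},\ldots,e^{-\alpha_N(H)},1,\ldots,1$. A product of $n-k-1$ of them omits at most $k$ roots. Consequently
$$\|{\wedge^{n-k-1}}d\pi_{o,t}(y)\|\leq e^{-(1-\theta_k)\Lambda(H)}.$$
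So $M$ is $(n-k-1)$-contracting if $\theta_k<1$, and strongly so if $\theta_k<1/2$. In the latter case $\theta_{k+1}\leq2\theta_k<1$, so $M$ is also $(n-k-2)$-contracting. Theorem \ref{thm-main} applies.
\end{proof}

For $\mathrm{SL}(l,\R)$ and for $\mathrm{SO}_0(l,1)$, we have $\theta_k=\min\{1,k/(l-1)\}$. For $\mathrm{SU}(l,1)$ and $\mathrm{Sp}(l,1)$ with $l\geq2$, and for $\mathrm F_4^{-20}$, the number $\theta_2$ equals $3/(2l)$, $2/(2l+1)$ and $2/11$, respectively.

\subsection{Cartan inclusions}

Let $\cR$ be the orbit equivalence relation of a free action $\Gamma\act Z$. Consider the inclusions $L^\infty(Z)\subset\mathcal M$ of a Cartan subalgebra in a von Neumann algebra with separable predual whose associated relation is $\cR$. We identify two of them if there is an isomorphism which is the identity on $L^\infty(Z)$. By \cite{FM77}, they are classified by $H^2(\cR,\T)=H^2(\Gamma,L^0(Z,\T))$. Theorem \ref{thm-lattice} therefore has the following consequence.

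\begin{cor}\label{cor-Cartan}
Let $\Gamma$ be a cocompact lattice in one of the groups
$$\mathrm{SL}(l,\R)\ (l\geq6),\quad\mathrm{SO}_0(l,1)\ (l\geq6),\quad\mathrm{SU}(l,1)\ (l\geq4),\quad\mathrm{Sp}(l,1)\ (l\geq2),\quad\mathrm F_4^{-20}.$$
Let $\cR$ be the orbit equivalence relation of any Bernoulli action $\Gamma\act Z$. Then
$$H^2(\cR,\T)\simeq H^2(\Gamma,\T).$$
Every Cartan inclusion with relation $\cR$ is a twisted crossed product $L^\infty(Z)\subset L^\infty(Z)\rtimes_\omega\Gamma$ by a scalar $2$-cocycle $\omega$, whose class in $H^2(\Gamma,\T)$ is unique.
\end{cor}

\begin{rem}\upshape
We close with some comments on earlier work and on the scope of the results.
\begin{itemize}
\item In degree one and for groups with property (T), the conclusion is contained in \cite{Po07}, which also allows nonabelian targets. The subject of this note is the case $k\geq2$.

\item Corollary \ref{cor-Cartan} is consistent with \cite{Ji16}, since $H^2(\Gamma,\Z\Gamma)=0$ for the groups in its list.

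\item Proposition \ref{prop-sparse} resembles the cosystolic inequalities of \cite{KKL16}. Gohla and Thom \cite{GT24} used such inequalities to study the second cohomology of measure preserving actions of $p$-adic lattices, with finite coefficients. Our proposition uses the Bernoulli structure, through Theorem \ref{thm-root}.

\item The vanishing of $\ell^2$-homology at the end of Section \ref{sec-chains} is of a classical kind, see \cite{DX84}. The additional work in Subsection \ref{subsec-real} is the reduction of measurable cycles to square integrable ones.

\item We do not claim that the ranges for $\R$ and $\T$, or the ranges in higher rank, are optimal. Compactness of $M$ is used throughout, so the question for $\mathrm{SL}(l,\Z)$ is not settled here.
\end{itemize}
\end{rem}

{\small
\begin{thebibliography}{CHV20}

\bibitem[Br82]{Br82} K. S. Brown, \textit{Cohomology of groups}. Graduate Texts in Mathematics 87, Springer, 1982.

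\bibitem[CHV20]{CHV20} E. Cs\'oka, V. Harangi and B. Vir\'ag, \textit{Entropy and expansion}. Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem[CL17]{CL17} E. Cs\'oka and G. Lippner, \textit{Invariant random perfect matchings in Cayley graphs}. Groups Geom. Dyn. \textbf{11} (2017).

\bibitem[DX84]{DX84} H. Donnelly and F. Xavier, \textit{On the differential form spectrum of negatively curved Riemannian manifolds}. Amer. J. Math. \textbf{106} (1984).

\bibitem[FF60]{FF60} H. Federer and W. H. Fleming, \textit{Normal and integral currents}. Ann. of Math. \textbf{72} (1960).

\bibitem[FM77]{FM77} J. Feldman and C. C. Moore, \textit{Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}. Trans. Amer. Math. Soc. \textbf{234} (1977).

\bibitem[Fo85]{Fo85} H. F\"ollmer, \textit{An entropy approach to the time reversal of diffusion processes}. In: Stochastic differential systems, Lecture Notes in Control and Information Sciences 69, Springer, 1985.

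\bibitem[Fr25]{Fr25} M. Fr\k{a}czyk, \textit{Infinitesimal containment and sparse factors of iid}. arXiv:2512.09301.

\bibitem[GT24]{GT24} L. Gohla and A. Thom, \textit{High-dimensional expansion and soficity of groups}. Preprint, 2024.

\bibitem[HIK21]{HIK21} K. Hasegawa, Y. Isono and T. Kanda, \textit{Note on bi-exactness for creation operators on Fock spaces}. arXiv preprint, 2021.

\bibitem[He78]{He78} S. Helgason, \textit{Differential geometry, Lie groups, and symmetric spaces}. Academic Press, 1978.

\bibitem[Ji16]{Ji16} Y. Jiang, \textit{A remark on $\T$-valued cohomology groups of algebraic group actions}. J. Funct. Anal. \textbf{271} (2016).

\bibitem[KKL16]{KKL16} T. Kaufman, D. Kazhdan and A. Lubotzky, \textit{Isoperimetric inequalities for Ramanujan complexes and topological expanders}. Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[KT02]{KT02} J. Kleinberg and \'E. Tardos, \textit{Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields}. J. ACM \textbf{49} (2002).

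\bibitem[Oz06]{Oz06} N. Ozawa, \textit{A Kurosh-type theorem for type $\mathrm{II}_1$ factors}. Int. Math. Res. Not. (2006).

\bibitem[Po07]{Po07} S. Popa, \textit{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}. Invent. Math. \textbf{170} (2007).

\end{thebibliography}
}

\end{document}
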